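\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caR}{\mathcal{R}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\fre}{\mathfrak{e}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Adiabatic theorem and Euler equations for quantum anharmonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum adiabatic theorem survives the thermodynamic limit as long as a spectral gap does. A crystal has no gap: however slowly it is driven, it emits phonons, and nothing in the gapped theory prevents these from multiplying. In this letter we prove an adiabatic theorem for anharmonic lattices in any dimension. The anharmonicity is small but fixed, the volume may be sent to infinity first, and the excess energy per site vanishes as a power of the driving rate. As an application, we derive the nonlinear Euler equations from the Schr\"odinger equation of the anharmonic chain at zero temperature, up to the first shock. The derivation uses no added noise, no ergodic hypothesis, and no semiclassical or weak coupling limit. Both results follow from a bound on time averages that holds for all states and is nearly linear in their excess energy.
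\end{abstract}

\maketitle

\subsection{Introduction}

A solid that is deformed slowly at zero temperature is expected to stay in its ground state. This expectation is what allows one to compute elastic constants and sound velocities from the ground state energy. The many-body adiabatic theorem of Bachmann, De Roeck and Fraas \cite{BDF} proves such a statement uniformly in the volume, provided that the spectrum is gapped. Acoustic phonons violate this hypothesis in every crystal, as do the Goldstone modes of superfluids and magnets.

In this letter we remove the hypothesis for anharmonic lattices, which include quantum Fermi--Pasta--Ulam chains. We also allow the state to vary slowly in space, and show that the chain then obeys the Euler equations. To our knowledge, neither statement was known for a system of interacting phonons at fixed $\hbar$ and fixed coupling.

The theorem of Born, Fock and Kato \cite{BornFock,Kato} was freed from the gap condition by Avron and Elgart \cite{AE}, with errors that are not uniform in the volume. The uniform theory of \cite{BDF} rests on the quasi-adiabatic flow \cite{HW}. It has been extended to fermions and to a gap in the bulk \cite{MT,HT,BTW}, and there are related results at low temperature \cite{GLMP,HLW}. Without a gap, linear response has been justified for free electrons in a mobility gap \cite{DEF} and for interacting fermions in one dimension \cite{PSS}, with a drive whose amplitude tends to zero. For drives of finite amplitude, Jak\v{s}i\'c, Pillet and Tauber \cite{JPT} showed that the adiabatic theorem for thermal states amounts to a statement about the expectation of $\dot H_s$. We shall estimate precisely this quantity. Scaling laws for gapless systems were predicted by Polkovnikov and Gritsev \cite{PG}.

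Derivations of the Euler equations from Hamiltonian dynamics meet a related obstacle, namely the lack of control on stationary states. The obstacle has been removed by adding noise \cite{OVY,BO}, by assuming an ergodic hypothesis \cite{NY}, or by treating harmonic chains, whose Euler equations are linear \cite{BHO,Hannani}. For classical lattices at zero temperature it is absent, because the particles are locally at rest \cite{OT}. A quantum chain keeps its zero-point motion, and this enters the equation of state.

We do not classify stationary states. We show instead that a time average cannot differ from its ground state value by much more than the excess energy. The proof is a renormalization of observables. It borrows the treatment of relevant, marginal and irrelevant terms from the theory of gradient fields \cite{GK,BY}, the use of $L^p$ estimates at small contrast from \cite{Meyers,NS}, and a stochastic representation in the spirit of \cite{BG}. The marginal term is controlled by the virial theorem, so that no flow of coupling constants has to be computed.

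\subsection{Gapless many-body adiabatic theorem}

Each site $x$ of the torus $\bbZ^d/L\bbZ^d$ carries a real displacement $\varphi_x$ with momentum $p_x$, and $N=L^d$. The strains are $r_i(x)=u+\varphi_{x+e_i}-\varphi_x$, where $u$ is a fixed mean strain, and
\begin{equation}\label{H}
H_s=\frac12\sum_xp_x^2+\sum_{x,i}v_s(r_i(x)),\qquad v_s(r)=\frac{\kappa_s}{2}r^2+\lambda U_s(r).
\end{equation}
The spring constant $\kappa_s>0$ and the Schwartz function $U_s$ are twice continuously differentiable in $s\in[0,1]$. For $d=1$ we allow $|u|\le u_*$, where $u_*$ is arbitrary but fixed. For $d\geq2$ we take $u=0$ and $U_s$ even. After removing the centre of mass, $H_s$ has a unique ground state $\Omega_s$, with energy $E_s$ and expectation $\omega_s$. For small $\lambda$ its gap is of order $1/L$, by (\ref{BL}) below. We consider
\begin{equation}\label{S}
i\varepsilon\partial_s\psi(s)=H_s\psi(s),\qquad e(s)=N^{-1}\langle H_s-E_s\rangle_{\psi(s)}.
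\end{equation}

The harmonic case $\lambda=0$ shows why the gapped theory does not apply. A mode with $|k|\ll\varepsilon$ has no time to move during the protocol. It ends with $(\sqrt{\kappa_1}-\sqrt{\kappa_0})^2/(4\sqrt{\kappa_0\kappa_1})$ quanta, however smooth the drive is. A light cone, whose volume is $\varepsilon^{-d}$, therefore contains an excitation with probability of order one. The method of \cite{BDF} needs this probability to be small. For $\lambda\neq0$ the excitations interact and can draw further energy from the drive, and we have to show that this does not run away.

\begin{theorem}\label{adiabatic}
There are $\lambda_0,a,C>0$, independent of $L$ and $\varepsilon\le1$, such that for $|\lambda|\le\lambda_0$ and every initial state with $e(0)\le1$,
\begin{equation}\label{main}
\sup_{0\le s\le1}e(s)\le C\big(e(0)+\varepsilon^a\big)^{9/10}.
\end{equation}
In particular, if $\psi(0)=\Omega_0$, then
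\begin{equation}\label{local}
|\langle O\rangle_{\psi(s)}-\omega_s(O)|\le C_O\,\varepsilon^{a/3}
\end{equation}
for every function $O$ of finitely many strains with bounded first and second derivatives.
\end{theorem}

The starting point is the energy balance $N\dot e=\langle\dot H_s\rangle-\omega_s(\dot H_s)$. For a general state the right hand side is of order $N\sqrt e$. This is useless, since $\dot e=\sqrt e$ has nonzero solutions that start at zero. The next theorem says that the square root disappears after averaging in time. We call it a Gr\"uneisen bound, because it limits the change of a generalized force per unit of excess energy.

\begin{theorem}\label{grun}
Let $H$ be one of the Hamiltonians (\ref{H}), with $|\lambda|\le\lambda_0$. Let a state evolve during a time $\tau$ with $H+Y_t$, where $Y_t=\sum_{x,i}y_t(r_i(x))$ and $|y_t'(r)|\le\zeta(1+|r|)$. Suppose that $\langle H-E\rangle\le Ne$ throughout. Let $O=\sum_{x,i}o(r_i(x))$, where either $o(r)=r^2$ or $o',o'',o'''$ are bounded and continuous, and $o$ is even if $d\ge2$. Then for all $0<\delta\le1/2$,
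\begin{equation}\label{G}
\frac1N\Big|\frac1\tau\int_0^\tau\langle O\rangle\,\d t-\omega(O)\Big|\le C\Big(\log\frac1\delta\Big)^{2/3}\fre,\qquad
\fre:=e+\delta+\delta^{-C}(1+e)(\tau^{-1}+\zeta).
\end{equation}
The constant $C$ does not depend on $L$ or on the state.
\end{theorem}

The idea is as follows. Up to a time derivative and an error of order $e$, an observable can be replaced by its evolution in imaginary time. This evolution turns it into a function of the coarse-grained strain. Large values of that strain cost energy and can be cut off, while for small values we expand. The linear term vanishes because the total strain is fixed. The quadratic term is controlled by the virial theorem. The remainder is smaller than the observable we started from, and we iterate.

\subsubsection{The ground state diffusion}

We fix $H$. By rescaling $\varphi$ and $t$ and absorbing $u$ into $U$, we may take $\kappa=1$, $u=0$, $\lambda\geq0$ and $\frac12\le v''\le2$. The symbol $\lesssim$ hides constants that depend only on $d,u_*$ and bounds on $\kappa,U,o$. We write $\partial$ for the gradient in $\varphi$, and $W''$ for the Hessian in $\varphi$ of a function $W$. Derivatives in $r$ are denoted by $D$, the lattice gradient by $\nabla$, and
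$$\Lambda=(\nabla^*\nabla)^{1/2},\qquad \Pi_t=\e^{-t\Lambda}.$$
The norm $\|\cdot\|$ is that of $\ell^2$ on the torus. We compute with Schwartz wave functions. The estimates extend to mixed states of finite energy by linearity and approximation.

Let $V$ be the potential energy and $W=-\log\Omega$. Brascamp and Lieb \cite{BL} showed that a potential that is more (less) convex than a harmonic one has a ground state that is more (less) log-concave than the corresponding Gaussian. Hence
\begin{equation}\label{BL}
\tfrac12\Lambda\le W''\le2\Lambda .
\end{equation}
It follows \cite{BL} that the variance in $\omega$ of a function $f$ is at most $\omega(\partial f\cdot\Lambda^{-1}\partial f)$, and that linear functions of $\varphi$ are sub-Gaussian with this variance.

For $\psi=h\Omega$ we have $\langle H-E\rangle=\frac12\omega(\|\partial h\|^2)$. This is the Dirichlet form of the diffusion $\d\varphi=-\partial W\,\d t+\d B$, with generator $\caL=\frac12\partial^2-\partial W\cdot\partial$ and semigroup $P_t$. Differentiating the eigenvalue equation gives
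\begin{equation}\label{newton}
\caL\,\partial W=-\partial V .
\end{equation}
A first consequence is a bound that needs no time average.

\begin{lemma}\label{static}
Let $X$ be a function of $r$ with $|D^2X[\xi,\xi]|\le b_X\|\xi\|^2$, and let $G^2=\omega(\|DX\|^2)$. In every state,
$$|\langle X\rangle-\omega(X)|\lesssim b_X\langle H-E\rangle+G^2/b_X .$$
\end{lemma}
\begin{proof}
We may assume that $X$ is smooth. For $|z|\le1/(4b_X)$ let $\varphi^z$ be the stationary diffusion associated with $V_z=V+zX$, driven by the same noise as the stationary diffusion $\varphi$. Put $\phi=\varphi-\varphi^z$ and $y=\partial W(\varphi)-\partial W_z(\varphi^z)$. Then $\dot\phi=-y$, and by (\ref{newton})
$$\frac{\d}{\d t}\bbE[\phi\cdot y]=-\bbE\|y\|^2-\bbE\big[\phi\cdot(\partial V_z(\varphi)-\partial V_z(\varphi^z))\big]+z\,\bbE[\phi\cdot\partial X(\varphi)].$$
The left hand side has zero long time average, and $V_z''\ge\Lambda^2/4$. Hence the long time average of $\bbE\|\nabla\phi\|^2$ is at most $16z^2G^2$. Taylor's formula gives $|\omega_z(X)-\omega(X)|\lesssim|z|G^2$. Integrating in $z$,
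\begin{equation}\label{secondorder}
H+zX\ge E+z\,\omega(X)-Cz^2G^2 .
\end{equation}
Now take $z=\pm1/(4b_X)$.
\end{proof}

We regard strain fields as periodic functions on $\bbZ^d$. It will be useful to admit all fields $r=c+\nabla\varphi$ with $c\in\bbR^d$, and to let $\rho_t(r)$ be the strain of the diffusion for the mean strain $c$, started at $r$. By (\ref{newton}), $Z=\Lambda\varphi-\partial W$ has the drift $\Lambda Z+\lambda\nabla^*U'(\rho)$. Its moments are bounded in time, so that
$$Z_t=-\lambda\,\bbE_t\int_t^\infty\Pi_{t''-t}\nabla^*U'(\rho_{t''})\,\d t'',$$
where $\bbE_t$ is the expectation given the past. Inserting this into $\d\varphi=(-\Lambda\varphi+Z)\d t+\d B$ yields
\begin{equation}\label{fixed}
\rho_t=\Pi_tr+n_t-\lambda\big(\caK U'(\rho)\big)_t,\qquad
(\caK g)_t=\int_0^t\d t'\int_{t'}^\infty\d t''\,\nabla\Pi_{t+t''-2t'}\nabla^*\,\bbE_{t'}g_{t''}.
\end{equation}
Here $n_t=\int_0^t\nabla\Pi_{t-t'}\d B_{t'}$ is a centred Gaussian field with bounded variance.

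\subsubsection{Coarse-grained norms}

Fix the exponents
$$\nu=10^{-3},\qquad \alpha=\frac{\nu}{d+3},\qquad q=1+\alpha,\qquad b=\frac1{72}.$$
The letters $R,S,T,M$ denote powers of two, $I_R=[R-1,2R-1]$, and $\xi^y=\xi(\cdot+y)$. Define the weights
$$m_R(x)=R^{1/4}(R+|x|)^{-d-1/4},\qquad w_T(R)=\min\{(R/T)^{2-\alpha},(T/R)^{1/2}\}.$$
Both have total mass of order one. Moreover $m_R*m_{R'}\lesssim m_{R+R'}$, and $m_{R'}\le(R'/R)^{1/4}m_R$ for $R'\ge R$. Subordination to the heat semigroup gives the usual bounds on the Poisson kernel,
\begin{equation}\label{kernel}
|\nabla^j\Pi_t(x)|\lesssim(1+t)^{1-j}(1+t+|x|)^{-d-1}\le(1+t)^{-j}m_{1+t}(x),\qquad j=0,1,2 .
\end{equation}
For a field $\xi$ and a random time-dependent field $g$ we set
\begin{align*}
\|\xi\|_{p,T}^p&=\sum_Rw_T(R)\sum_xm_{T+R}(x)\,|\Pi_{R-1}\xi(x)|^p,\\
\tn{g}_{p,T}^p&=\sum_Rw_T(R)\,a_R(g),\qquad a_R(g)=\frac1R\int_{I_R}\d t\sum_xm_{T+R}(x)\,\bbE|g_t(x)|^p .
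\end{align*}
Thus $\|\xi\|_{p,T}$ measures $\xi$ near the origin at resolution $T$, and gives little weight to finer details. Up to constants these norms increase with $p$. We need five further properties.

First, (\ref{kernel}) and Jensen's inequality give
\begin{equation}\label{N1}
\tn{\Pi\xi}_{p,T}\lesssim\|\xi\|_{p,T},\qquad\|\xi\|_{p,T}^p\lesssim\sum_xm_T(x)|\xi(x)|^p .
\end{equation}
Second, let $\Av$ be the average over $t\in I_S$, over $y\in[0,S)^d$ and over the noise. By (\ref{N1}),
\begin{equation}\label{N2}
\Av\|g_t^y\|_{p,T}^p\lesssim\tn{g}_{p,S}^p\qquad(T\le S).
\end{equation}
Third, summing over one period,
\begin{equation}\label{N3}
\sum_y\|\xi^y\|_{2q,T}^2\lesssim T^\nu\|\xi\|^2,\qquad\sum_y\|(\nabla\phi)^y\|_{2q,T}^2\lesssim T^{\nu-2}\|\phi\|^2 .
\end{equation}
Indeed, the power $1/q$ is subadditive and $\sum_xm_R(x)^{1/q}\lesssim R^{d\alpha}$. The first sum is therefore at most a constant times $\sum_Rw_T(R)^{1/q}(T+R)^{d\alpha}\|\Pi_{R-1}\xi\|^2$. For the second we also use $\|\Pi_{R-1}\nabla\phi\|\lesssim\|\phi\|/R$ and $2-3\alpha\le(2-\alpha)/q<2$.

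Fourth, let $S=MT$, $t\in I_S$ and $y\in[0,S)^d$. Then $\Pi_t\xi$ is nearly constant on the scale $T$. With $c_\xi=\Pi_t\xi(y)$ and $q\le p\le2q$,
\begin{equation}\label{N4}
|c_\xi|\lesssim\|\xi\|_{q,S},\qquad\|\Pi_t\xi^y-c_\xi\|_{p,T}\lesssim M^{-1/12}\|\xi\|_{p,S}.
\end{equation}
To see this, apply (\ref{kernel}) to $\Pi_t\xi=\Pi_{t-S/2+1}\Pi_{S/2-1}\xi$. This gives the first bound, and $|\Pi_t\xi(y+x)-c_\xi|\lesssim(|x|/S)\|\xi\|_{q,S}$ for $|x|\le S$. For $|x|>S$ we have $m_T\lesssim M^{-1/4}m_S$. By (\ref{N1}), each region contributes at most a constant times $M^{-1/4}\|\xi\|^p_{p,S}$ to the $p$-th power of the norm.

Fifth, in the ground state $\Pi_{R-1}r(x)$ is centred and sub-Gaussian with variance $\lesssim R^{-2}$. Minkowski's inequality gives $\omega(\|r\|_{q,T}^p)^{1/p}\lesssim\sqrt p/T$ for $p\geq q$, and so
\begin{equation}\label{N5}
\omega(\|r\|_{q,T})\lesssim T^{-1},\qquad\omega(\|r\|_{q,T}>\theta)\le2\e^{-c(T\theta)^2}.
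\end{equation}

\begin{lemma}\label{CZ}
For $1<p<\infty$, $\tn{\caK g}_{p,T}\le C_p\tn{g}_{p,T}$, uniformly in $T$ and $L$.
\end{lemma}
\begin{proof}
The map $g\mapsto\int_0^t\nabla\Pi_{t-t'}g_{t'}\d t'$ has the symbol $(\e^{ik_j}-1)/(ik_0+\Lambda(k))$. It is bounded on $L^p(\bbR\times\bbZ^d)$ by the Marcinkiewicz multiplier theorem \cite{Stein}. The operator $\caK$ is composed of this map, a conditional expectation and the adjoint map. It is therefore bounded on $L^p$ without weights.

Consider the part of $\caK$ that takes times $t''\in I_{R'}$ to times $t\in I_R$. If $R'\le R/4$ or $R'\ge4R$, then $t+t''-2t'$ is comparable to $\max(R,R')$. By (\ref{kernel}), this part is dominated by $c(R,R')$ times an average with spatial kernel $m_{\max(R,R')}$. Here $c(R,R')=(R'/R)^2$ in the first case and $c(R,R')=R/R'$ in the second. For the remaining $R'$ put $c(R,R')=1$, and divide $\bbZ^d$ into cubes of side $R$, on which $m_{T+R}$ is constant up to a factor. Between neighbouring cubes we use the unweighted bound. Between the others, (\ref{kernel}) integrated over the times gives the kernel $R|x|^{-d-1}\lesssim m_R(x)$.

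Since $\sum_{R'}c(R,R')\lesssim1$, Jensen's inequality yields
$$a_R(\caK g)\lesssim\sum_{R'}c(R,R')\max\Big\{1,\frac{T+R}{T+R'}\Big\}^{1/4}a_{R'}(g).$$
The product of the maximum, to the power $1/4$, with $w_T(R)/w_T(R')$ is $\lesssim(R/R')^{2-\alpha}$ for $R\ge R'$, and $\lesssim(R'/R)^{1/2}$ for $R<R'$. Both are summable in $R$ against $c(R,R')$.
\end{proof}

Take $\lambda$ so small that (\ref{fixed}) is a contraction for $q\le p\le8$. Taking differences in (\ref{fixed}), and then limits of difference quotients, we find
\begin{gather*}
D\rho=\Pi-\lambda\caK[U''D\rho],\qquad D^2\rho=-\lambda\caK[U''D^2\rho+U'''(D\rho)^2],\\
D^3\rho=-\lambda\caK[U''D^3\rho+3U'''D\rho\,D^2\rho+U''''(D\rho)^3].
\end{gather*}
Lemma \ref{CZ} and H\"older's inequality now give the following bounds. They hold for all initial fields and at every scale, which we omit from the notation:
\begin{equation}\label{flow}
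\begin{gathered}
\tn{\rho(r)-\rho(r')-\Pi(r-r')}_q\lesssim\lambda\|r-r'\|_q,\qquad
\tn{D\rho[\xi]-\Pi\xi}_p\lesssim\lambda\|\xi\|_p\quad(q\le p\le4q),\\
\tn{D^2\rho[\xi_1,\xi_2]}_p\lesssim\lambda\|\xi_1\|_{2p}\|\xi_2\|_{2p}\quad(p=q,2q),\qquad
\tn{D^3\rho[\xi_1,\xi_2,\xi_3]}_q\lesssim\lambda\prod_j\|\xi_j\|_{4q}.
\end{gathered}
\end{equation}

\subsubsection{The counter-diabatic term}

For the state in Theorem \ref{grun} and a function $f$ of the strain, define
$$\sigma(f)=\frac1{N\tau}\sum_x\int_0^\tau\langle f(r^x)\rangle\,\d t-\omega(f).$$
If $d\ge2$, we also average over the reflections and permutations of the axes. They are symmetries of $H$ and $O$, and they change our norms by bounded factors. Since the strains sum to zero, $\sigma$ vanishes on all affine functions.

For $\theta\le1$, let $\|f\|_{T,\theta}$ be the smallest $A$ such that $f$ is $C^3$ and, at every $r$,
\begin{equation}\label{class}
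|D^kf[\xi_1,\dots,\xi_k]|\le A\,\theta^{2-k}\prod_j\|\xi_j\|_{p_k,T},\qquad k=1,2,3,\qquad(p_1,p_2,p_3)=(q,2q,4q).
\end{equation}
The model for such a function is the square of the strain at scale $T$, cut off at amplitude $\theta$.

For $S\geq2$, let $\varkappa$ be the affine function on $I_S$ with $\Av\varkappa(t)=1$ and $\Av t\varkappa(t)=0$. It is bounded uniformly in $S$. We renormalize observables by
$$(\caR_Sf)(r)=\Av\big[\varkappa(t)f(\rho_t^y(r))\big].$$
The chain rule, (\ref{N2}) and (\ref{flow}) show that
\begin{equation}\label{push}
\|\caR_Sf\|_{S,\theta}\lesssim\|f\|_{T,\theta}\qquad(T\le S).
\end{equation}
All scales below are bounded by a fixed power of $1/\delta$. We choose the exponent $C$ in $\fre$ so that $S^3\le\delta^{-C}$ for each of them.

\begin{lemma}\label{cost}
Suppose that $f$ satisfies (\ref{class}) for $k=1,2$ and $\theta=1$.

(a) If $Df$ vanishes outside a set $\mathcal W$, then $|\sigma(f)|\lesssim AT^\nu(e+\omega(\mathcal W))$.

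(b) If $T\le S$, then $|\sigma(f)-\sigma(\caR_Sf)|\lesssim AS^\nu\fre$.
\end{lemma}
\begin{proof}
Let $F=\sum_xf(r^x)$. By (\ref{N3}) and the Cauchy--Schwarz inequality, Lemma \ref{static} applies to $F$ with $b_X=CAT^\nu$ and $G^2\lesssim A^2T^\nu N\omega(\mathcal W)$. This is (a).

For (b), put
$$J=\int_0^{2S-1}k(t)P_tF\,\d t,\qquad k(t)=-\frac1S\int_{I_S}(t'-t)_+\,\varkappa(t')\,\d t'.$$
We have $k(0)=0$, $k'(0)=1$ and $|k(t)|\lesssim t$. Two integrations by parts give
$$\caL^2J=F-\sum_x(\caR_Sf)(r^x).$$
The operator $K=i[H,J]=\frac12(p\cdot\partial J+\partial J\cdot p)$ plays the role of the quasi-adiabatic generator at scale $S$. One has $i[H,K]=p\cdot J''p-\partial J\cdot\partial V-\frac14\partial^4J$. Substituting $\psi=h\Omega$, integrating by parts and using (\ref{newton}), we obtain
\begin{equation}\label{identity}
\frac{\d}{\d t}\langle K\rangle=\omega(\partial\bar h\cdot J''\partial h)-\langle\caL^2J\rangle-\langle\partial J\cdot\partial Y_t\rangle .
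\end{equation}
The first term is at most $2Ne\sup\|J''\|$. To bound the Hessian, let $\xi=\nabla\phi$. Then
$$|\phi\cdot J''\phi|\lesssim A\sum_{R\le S}R^2\sum_y\frac1R\int_{I_R}\d t\;\bbE\Big(\|D\rho_t[\xi]^y\|_{2q,T}^2+\|D^2\rho_t[\xi,\xi]^y\|_{q,T}\Big).$$
By (\ref{N1}) and H\"older's inequality, each of the two terms is bounded by the power $1/q$ of an average with weight $m_T(\cdot-y)$. This power is concave, so in the sum over $y$ we may replace $m_T$ by $m_S*m_T\lesssim m_S$. By (\ref{flow}), the sum over $y$ is then $\lesssim w_S(R)^{-1/q}\sum_y\|\xi^y\|_{2q,S}^2$. Since $\sum_{R\le S}R^2w_S(R)^{-1/q}\lesssim S^2$, (\ref{N3}) gives
$$\|J''\|\lesssim AS^\nu .$$
The same computation for the first derivative gives $\|\partial J\|\lesssim AS^3\sqrt N$. Also $\langle\|p\|^2+\|r\|^2\rangle\lesssim N(1+e)$. Hence $|\langle K\rangle|\lesssim AS^3N(1+e)$, and the last term of (\ref{identity}) is at most $\zeta$ times this bound. Average (\ref{identity}) over time and use $\omega(\caL^2J)=0$.
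\end{proof}

\subsubsection{The renormalization step}

We first define a cutoff. Let $\chi$ be smooth, equal to one on $[0,1]$ and to zero on $[2,\infty)$, and put
$$\chi_{S,\theta}(r)=\chi\Big(\sum_Rw_S(R)\sum_xm_{S+R}(x)\Big[\big(1+\theta^{-2}|\Pi_{R-1}r(x)|^2\big)^{q/2}-1\Big]\Big).$$
It equals one if $\|r\|_{q,S}\le\theta$, and it is supported in a ball $\|r\|_{q,S}\lesssim\theta$. We call this the small field ball. H\"older's inequality gives $|D^k\chi_{S,\theta}|\lesssim\theta^{-k}\prod_j\|\xi_j\|_{p_k,S}$. Consequently:
\begin{equation}\label{leibniz}
\text{if $h(0)=0$ and $h$ satisfies (\ref{class}) at scale $S$ on the small field ball, then }\|\chi_{S,\theta}h\|_{S,\theta}\lesssim A .
\end{equation}
The marginal observable is
$$Q_S(r)=\tfrac12\Av\big[\varkappa(t)|\Pi_tr(y)|^2\big].$$
By (\ref{N4}), $\|\chi_{S,\theta}Q_S\|_{S,\theta}\lesssim1$. On constant fields, $Q_S(c)=|c|^2/2$.

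Now let $M$ be a large constant, to be fixed in the proof of Theorem \ref{grun}, and assume $\lambda\le1/M$. Constants hidden in $\lesssim$ do not depend on $M$. Choose $T_0\ge M$, of order $\sqrt{\log(1/\delta)}$, so large that the tail probability in (\ref{N5}) is at most $\delta$ when $T\theta\ge T_0$, and that $\omega(r_i(0)^21_{|r_i(0)|>T_0/2})\le\delta$. Put
$$T_n=M^nT_0,\qquad\theta_n=M^{-bn},\qquad f_n=\chi_{T_n,\theta_n}Q_{T_n},\qquad B_n=\sup\{|\sigma(f)|:\|f\|_{T_n,\theta_n}\le1\}.$$

\begin{lemma}\label{step}
Let $\|f\|_{T_n,\theta_n}\le1$, and let $\bar f$ be the restriction of $f$ to constant fields. If the Hessian of $\bar f$ at zero is $\gamma$ times the identity, then
$$|\sigma(f)-\gamma\,\sigma(f_{n+1})|\lesssim M^{-b}B_{n+1}+T_{n+1}^\nu\fre .$$
\end{lemma}
\begin{proof}
Write $T,S,\theta,\theta'$ for $T_n,T_{n+1},\theta_n,\theta_{n+1}$, and let $r$ lie in the small field ball for $(S,\theta')$.

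We first show that $f$ is evaluated near a constant field. Let $c_r=\Pi_tr(y)$ and $z=\rho_t^y(r)-c_r$, so that $|c_r|\lesssim\theta'$. Compare $\rho(r)$ with $\rho(r')$, where $r'$ has the law $\omega$ and is independent of the noise. Then $\rho_t(r')$ also has the law $\omega$. By (\ref{N2}), (\ref{N4}), (\ref{N5}) and (\ref{flow}),
$$\Av\|z\|_{q,T}\lesssim T^{-1}+(\lambda+M^{-1/12})\theta'\lesssim M^{-1/12}\theta .$$
In the same way, $D\rho_t[\xi]^y=c_\xi+z_\xi$ with $(\Av\|z_\xi\|_{p,T}^p)^{1/p}\lesssim M^{-1/12}\|\xi\|_{p,S}$ for $p=q,2q$.

The function $c\mapsto f(c+z)-\bar f(c)$ on $\bbR^d$ is bounded by $\theta\|z\|_{q,T}$, and its $k$-th derivatives are $\lesssim\theta^{2-k}$ for $k=1,2,3$. The Landau--Kolmogorov interpolation inequality therefore bounds its $k$-th derivatives by $C\theta^{2-k}(\|z\|_{q,T}/\theta)^{1/3}$ for $k=1,2$. Since $M^{-1/36}=M^{-2b}$, the chain rule gives
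\begin{align*}
D(\caR_Sf)[\xi]&=\Av\big[\varkappa\,D\bar f(c_r)[c_\xi]\big]+O(M^{-2b}\theta)\|\xi\|_{q,S},\\
D^2(\caR_Sf)[\xi_1,\xi_2]&=\Av\big[\varkappa\,D^2\bar f(c_r)[c_{\xi_1},c_{\xi_2}]\big]+O(M^{-2b})\|\xi_1\|_{2q,S}\|\xi_2\|_{2q,S}.
\end{align*}
The second error includes the term $Df[D^2\rho]$, which is of order $\lambda\theta$.

Next we expand,
$$D\bar f(c_r)=D\bar f(0)+\gamma c_r+O(\theta'^2/\theta),\qquad D^2\bar f(c_r)=\gamma+O(\theta'/\theta).$$
Subtract from $\caR_Sf$ its value at zero and the linear function $\Av[\varkappa\,D\bar f(0)[c_r]]$, and call the result $h$. On the small field ball, $h-\gamma Q_S$ satisfies (\ref{class}) for $(S,\theta')$ with $A\lesssim M^{-b}$. For $k=1,2$ we have just shown this. For $k=3$ it follows from (\ref{push}) and $\theta^{-1}=M^{-b}\theta'^{-1}$. Finally, with $\chi'=\chi_{S,\theta'}$,
$$h=\gamma f_{n+1}+\chi'\,(h-\gamma Q_S)+(1-\chi')h .$$
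By (\ref{leibniz}), the second term contributes $\lesssim M^{-b}B_{n+1}$ to $\sigma(h)$. The third satisfies the hypothesis of Lemma \ref{cost}(a) with $A\lesssim1$ and $\mathcal W=\{\|r\|_{q,S}>\theta'\}$, so it contributes $\lesssim S^\nu(e+\delta)$. Since $\sigma(h)=\sigma(\caR_Sf)$, Lemma \ref{cost}(b) concludes the proof.
\end{proof}

\subsubsection{The marginal term}

Lemma \ref{step} does not reduce the coefficient $\gamma$. We therefore need independent information on $\sigma(f_n)$ at one scale. Note first that (\ref{push}) with $T=1$ and Lemma \ref{cost}(b) give
\begin{equation}\label{first}
|\sigma(o(r_i(0)))|\lesssim B_0+T_0^\nu\fre
\end{equation}
for every $o$ with bounded $o',o'',o'''$.

\begin{lemma}\label{virial}
Both $|\sigma(|r(0)|^2)|$ and $|\sigma(f_0)|$ are $\lesssim M^{-1}B_0+T_0^{1+\nu}\fre$.
\end{lemma}
\begin{proof}
\emph{The virial identity.} Let $\mathsf A$ be $\Pi_{1/\delta}$ composed with the projection on fields of mean zero. We claim that $\|\mathsf Ap\|^2$, $\|\mathsf Ar\|^2$ and $\|\mathsf AU'(r)\|^2$ have expectations $\lesssim N(e+\delta)$. For the first and $\psi=h\Omega$, we use
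$$\langle\|\mathsf Ap\|^2\rangle=\omega(\|\mathsf A\partial h\|^2)+\langle\tr\mathsf A^2W''-\|\mathsf A\partial W\|^2\rangle,$$
together with (\ref{BL}) and $\tr\mathsf A^2\lesssim\delta N$. The other two are functions $X$ with bounded Hessian and $G^2\lesssim\omega(X)$. The variance bound below (\ref{BL}) gives $\omega(X)\lesssim\delta N$, and Lemma \ref{static} proves the claim.

The symmetrized product $\varphi\cdot(1-\mathsf A^2)p$ has an expectation $\lesssim\delta^{-1}N(1+e)$, because $\|(1-\mathsf A^2)\varphi\|\lesssim\delta^{-1}\|r\|$. Its time derivative is
$$p\cdot(1-\mathsf A^2)p-r\cdot(1-\mathsf A^2)\big(v'(r)+DY_t\big).$$
By the claim, the time average of $\|p\|^2-r\cdot v'(r)$ is thus $O(N\fre)$. In the ground state this quantity vanishes. We subtract it from $2(H-E)$, whose expectation lies in $[0,2Ne]$, and find
$$\sum_i\sigma\Big(2r_i(0)^2+\lambda\big[2U(r_i(0))+r_i(0)U'(r_i(0))\big]\Big)=O(\fre).$$
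With (\ref{first}), this is the first assertion.

\emph{Passage to the scale $T_0$.} Let $o_1$ be smooth, even, of compact support and equal to $r^2/2$ on $[-1,1]$. Put $o(r)=T_0^2o_1(r/T_0)$ and $f=\sum_io(r_i(0))$. Lemma \ref{static} gives $|\sigma(f-\frac12|r(0)|^2)|\lesssim e+\delta$. Since $\|f\|_{1,1}\lesssim T_0$, Lemma \ref{cost}(b) allows us to replace $f$ by $h=\caR_{T_0}f-(\caR_{T_0}f)(0)$ at the cost $T_0^{1+\nu}\fre$.

Let $r$ be in the small field ball for $(T_0,1)$. In (\ref{fixed}), $\Pi_tr(y)$ is bounded and $\tn{\caK U'(\rho)}_{p}\le C_p\sup|U'|$. Hence $\Av|\rho_t(y)|^p\lesssim1$ for each fixed $p$, in particular for the exponent dual to $q$. Also $\Av|\bbE\rho_t(y)-\Pi_tr(y)|\lesssim\lambda$. The truncation satisfies
$$|o'(r)|\lesssim|r|,\quad|o'(r)-r|\lesssim r^2/T_0,\quad|o''(r)|\lesssim1,\quad|o''(r)-1|\lesssim|r|/T_0,\quad|o'''(r)|\lesssim1/T_0 .$$
We apply the chain rule to $h$. By (\ref{flow}) and H\"older's inequality, every term containing $D\rho-\Pi$, $D^2\rho$ or $D^3\rho$ is of order $\lambda$. In the other terms, the factors $\Pi_t\xi(y)$ are bounded by (\ref{N4}). It follows that $h-Q_{T_0}$ satisfies (\ref{class}) on the ball with $A\lesssim\lambda+1/T_0\lesssim1/M$.

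Decompose $h$ as at the end of the previous proof. This time Lemma \ref{cost}(a) is used with $A\lesssim T_0$. We obtain $|\sigma(h)-\sigma(f_0)|\lesssim M^{-1}B_0+T_0^{1+\nu}\fre$.
\end{proof}

\subsubsection{Proof of the theorems}

\paragraph{Theorem \ref{grun}.}
The hypothesis on the Hessian in Lemma \ref{step} is automatic for $d=1$. For $d\ge2$ we achieve it by averaging $f$ over the symmetries. This preserves $\sigma(f)$ and changes the norm by a bounded factor. Always $|\gamma|\lesssim1$, and $\gamma=1$ for $f=f_n$. Applying the lemma to $f_n$ and to a general $f$ gives
\begin{align}
|\sigma(f_{n+1})|&\le|\sigma(f_n)|+C\big(M^{-b}B_{n+1}+T_{n+1}^\nu\fre\big),\label{up}\\
B_n&\lesssim|\sigma(f_{n+1})|+M^{-b}B_{n+1}+T_{n+1}^\nu\fre .\label{down}
\end{align}
Let $\mu=M^{b/2}$, which exceeds $2M^\nu$ for large $M$. Put $n_*=\lceil\log_2(1/\delta)\rceil$ and $B=\max_{n\le n_*}\mu^{-n}B_n$. Lemma \ref{cost}(a), with $\mathcal W$ the whole space, gives $B_n\lesssim T_n^\nu(1+e)$. So $B$ is finite, and $\mu^{-n_*}B_{n_*}\lesssim T_0^\nu\fre$.

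Starting from Lemma \ref{virial} and summing (\ref{up}), we get
$$|\sigma(f_n)|\lesssim\mu^n\big(M^{-b}B+T_0^{1+\nu}\fre\big),\qquad n\le n_* .$$
Inserting this into (\ref{down}), we obtain
$$B\lesssim M^{-b/2}B+\mu T_0^{1+\nu}\fre .$$
We now fix $M$ so large that the first term can be absorbed, and then fix $\lambda_0$. The largest scale used is $T_{n_*}$, which is indeed bounded by a power of $1/\delta$. We conclude that $B_0\le CT_0^{1+\nu}\fre$. Since $T_0^{1+\nu}\le C(\log1/\delta)^{2/3}$, the bound (\ref{G}) follows from (\ref{first}) and Lemma \ref{virial}. \hfill$\square$

\paragraph{Theorem \ref{adiabatic}.}
The energy balance gives $|\dot e|\lesssim1+e$, so $e(s)\lesssim1$, and we may assume that $\varepsilon$ is small. Divide $[0,1]$ into intervals $[s_0,s_0+\eta]$ with $\eta$ of order $\sqrt\varepsilon$. On each of them apply Theorem \ref{grun} with $H=H_{s_0}$, $Y=H_s-H_{s_0}$ and $O=\dot H_{s_0}$. Then $\tau^{-1}+\zeta\lesssim\sqrt\varepsilon$, and the excess energy per site is at most $e(s_0)+C\eta$. With $\Gamma=(\log1/\delta)^{2/3}$, the energy $\langle H_s\rangle$ increases on the interval by at most
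$$\eta\,\omega_{s_0}(\dot H_{s_0})+CN\eta\,\Gamma\big(e(s_0)+\delta+\delta^{-C}\sqrt\varepsilon\big).$$
By (\ref{secondorder}), the ground state energy increases by at least $\eta\,\omega_{s_0}(\dot H_{s_0})-CN\eta^2$. Gronwall's inequality yields
$$e(s)\le C\e^{C\Gamma}\big(e(0)+\delta+\delta^{-C}\sqrt\varepsilon\big).$$
Take $a=1/(2C+2)$ and $\delta=\min\{1/2,e(0)+\varepsilon^a\}$. As $\e^{C\Gamma}$ grows more slowly than any power of $1/\delta$, this is (\ref{main}). If $\psi(0)=\Omega_0$, the state is translation invariant. Lemma \ref{static}, applied to the sum of the translates of $O$ with $b_X$ of order $e(s)^{-1/2}$, then gives (\ref{local}). \hfill$\square$

\subsection{Euler equations}

Theorem \ref{grun} is also the missing ingredient in the hydrodynamic limit. We take $d=1$, a fixed potential $v(r)=r^2/2+\lambda U(r)$, and we restore the centre of mass. Let $g_L(u)$ be the ground state energy per site of the ring with mean strain $u$. We show below that $g=\lim_Lg_L$ exists, is $C^3$ and satisfies $\frac12\le g''\le2$. The Euler equations for the strain $\bar r(y,t)$ and the velocity $\bar p(y,t)$ are
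\begin{equation}\label{euler}
\partial_t\bar r=\partial_y\bar p,\qquad\partial_t\bar p=\partial_y\,g'(\bar r),\qquad y\in\bbR/\bbZ .
\end{equation}
The tension $g'$ is that of the quantum ground state, and it differs from the classical tension $v'$. We measure the distance from a solution by the relative energy \cite{Dafermos},
$$\caE_L(t)=\frac1L\sum_x\Big\langle\frac12(p_x-\bar p)^2+v(r_x)-g(\bar r)-g'(\bar r)(r_x-\bar r)\Big\rangle .$$
Here $\bar r,\bar p$ are evaluated at $(x/L,t)$, and the state is evaluated at the microscopic time $Lt$. Initial states with $\caE_L(0)\to0$ are obtained by joining boosted ground states of segments of length $\ell$, with $1\ll\ell\ll L$.

\begin{theorem}\label{hydro}
Let $|\lambda|\le\lambda_0$, and let $(\bar r,\bar p)$ be a $C^1$ solution of (\ref{euler}) for $0\le t\le t_*$, with $|\bar r|\le u_*-1$. If $\caE_L(0)\to0$ as $L\to\infty$, then $\caE_L(t)\to0$ uniformly on $[0,t_*]$. Moreover, for every continuous function $j$, at time $Lt$ and in mean square,
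$$\frac1L\sum_xj(x/L)\,r_x\to\int j\,\bar r(\cdot,t)\,\d y,\qquad\frac1L\sum_xj(x/L)\,p_x\to\int j\,\bar p(\cdot,t)\,\d y .$$
\end{theorem}

\paragraph{The equation of state.}
We have $g_L'(u)=u+\lambda\pi_L(u)$, where $\pi_L(u)$ is the ground state expectation of $U'(r_0)$. By ergodicity of the diffusion at fixed $L$, $\pi_L(u)$ is the limit as $S\to\infty$ of $\caR_SU'$ at the constant field $u$. By (\ref{push}), $\pi_L$ is therefore bounded in $C^{2,1}(\bbR)$ uniformly in $L$. In particular $\frac12\le g_L''\le2$ for small $\lambda$.

Consider a window of $\ell$ bonds in a larger ring. The operators $r_1,\dots,r_\ell$ and $p_1+p_{\ell+1},p_2,\dots,p_\ell$ satisfy the commutation relations of a ring of length $\ell$. Their means $\hat r$ and $\hat p$ commute with all of them. The Hamiltonian of this small ring is
\begin{equation}\label{window}
H^\ell=\ell\big(\tfrac12\hat p^2+g_\ell(\hat r)+\hat e\big),\qquad\hat e\ge0,
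\end{equation}
where $\hat e$ is its excess energy per site. Averaged over the position of the window, $H^\ell/\ell$ equals $H/L$ up to $\ell^{-1}$ times a bounded multiple of the kinetic energy per site. In the ground state, convexity gives $g_L\ge g_\ell-C/\ell$. Hence $g_L$ converges, and $\pi_L$ converges locally in $C^2$ to a function $\pi$, with $g'(u)=u+\lambda\pi(u)$.

In the setting of the theorem the energy per site is bounded. We write $o(1)$ for errors that vanish uniformly in $t$ when first $L\to\infty$ and then $\ell\to\infty$. The functions $g_\ell-g$ are uniformly bounded and tend to zero locally uniformly. So (\ref{window}) and the convexity of $g$ imply
\begin{equation}\label{coercive}
\frac1L\sum_{\text{windows}}\Big\langle\hat e+\frac12(\hat p-\bar p)^2+\frac14(\hat r-\bar r)^2\Big\rangle\le\caE_L(t)+o(1).
\end{equation}
It thus suffices to bound $\caE_L(t)$ from above.

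\paragraph{Local dynamics.}
Let $O=\sum_{x=1}^\ell U'(r_x)$, and let $O(t)$ be its evolution with $H^\ell$. Up to terms that commute with the small ring,
$$H-H^\ell=-p_1p_{\ell+1}+v(r_0)+v(r_{\ell+1}).$$
Let $A$ be one of $p_1,p_{\ell+1},r_0,r_{\ell+1}$. Its commutators with the variables of the small ring are scalars, and all but a bounded number vanish. For a Schwartz function $f$, Fourier inversion gives $\|[A,f(r)]\|\le C_f\|[A,r]\|$ in operator norm. As in \cite{NRSS}, we commute the equations of motion with $A$, sum the norms over the small ring and apply Gronwall's inequality. This gives $\|[A,O(t)]\|\le C\e^{Ct}$, uniformly in $\ell$.

By Duhamel's formula, the expectations of $O/\ell$ under $H$ and under $H^\ell$ differ by at most $C\e^{C\tau}/\ell$ during a microscopic time $\tau$, on average over the windows. To the dynamics of $H^\ell$ we apply Theorem \ref{grun} with $Y=0$, in each sector of $\hat r$ and $\hat p$ with $|\hat r|\le u_*$. In the other sectors we use that $U'$ is bounded and $(\hat r-\bar r)^2\ge1$. On average over the windows, the time average of $\langle O\rangle/\ell$ therefore differs from $\langle\pi(\hat r)\rangle$ by at most
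\begin{equation}\label{replace}
C\Gamma\Big(\big\langle\hat e+(\hat r-\bar r)^2\big\rangle+\delta+\delta^{-C}\tau^{-1}\Big)+o(1),
\end{equation}
where the right hand side is evaluated at the beginning of the time interval.

\paragraph{Relative energy.}
Use the conservation of $H$, the equations of motion $\dot r_x=p_{x+1}-p_x$ and $\dot p_x=v'(r_x)-v'(r_{x-1})$, and (\ref{euler}). After a summation by parts, the terms linear in $p_x$ cancel, and
$$\frac{\d\caE_L}{\d t}=\frac\lambda L\sum_x\partial_y\bar p\,\big\langle U'(r_x)-\pi(\bar r)-\pi'(\bar r)(r_x-\bar r)\big\rangle+o(1).$$
We integrate in $t$. The coefficients are continuous in the macroscopic variables. We may thus replace $r_x$ by $\hat r$ in the linear term, and $U'(r_x)$ by its average over a window and a time $\tau$. By (\ref{replace}), this average can in turn be replaced by $\pi(\hat r)$. What remains is a Taylor remainder, bounded by $C(\hat r-\bar r)^2$. With (\ref{coercive}),
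$$\caE_L(t)\le\caE_L(0)+C\Gamma\int_0^t\big(\caE_L(t')+\delta+\delta^{-C}\tau^{-1}\big)\d t'+o(1).$$
Apply Gronwall's inequality, and let $L$, $\ell$ and $\tau$ tend to infinity in this order. We find $\limsup_L\sup_t\caE_L(t)\le\delta\,\e^{C\Gamma t_*}$, which tends to zero with $\delta$. The convergence of the fields follows from (\ref{coercive}). \hfill$\square$

\subsection{Diabatic excitations}

In a gapped system, a smooth protocol leaves excitations with a density smaller than any power of $\varepsilon$ \cite{BDF}. The harmonic example shows that this cannot hold here, since its soft modes alone carry an energy of order $\varepsilon^{d+1}$ per site \cite{PG}. The power law in (\ref{main}) is thus of the right type. Our exponent $a$ is very small, and we have not tried to reach the harmonic one.

The bound (\ref{main}) also limits the amplification of excitations that are present initially. A small excess energy per site stays small, uniformly as $\varepsilon\to0$. This holds whatever the distribution of that energy in space and frequency, and whether or not the system thermalizes.

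Three restrictions of the proof should be kept in mind. The anharmonicity must be small, although it is independent of the volume and of the rate. The displacement is scalar. Finally, the virial theorem controls a single marginal observable. For $d\ge2$ the other quadratic forms in the strain are removed by lattice symmetry, which a general flow would break. This is why Theorem \ref{hydro} is stated for $d=1$.

\subsection{Conclusion}

We have proved an adiabatic theorem for interacting lattices with acoustic phonons, uniformly in the volume. The role of the spectral gap is taken by a bound on time averages that is linear in the excess energy up to a power of a logarithm. It is obtained by renormalizing observables along the ground state diffusion, with one counter-diabatic term for each scale. The same bound replaces the ergodic hypothesis in the hydrodynamic limit at zero temperature, and yields the Euler equations of the quantum anharmonic chain. Establishing such a bound for superfluids and antiferromagnets remains open.

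\end{document}
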